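\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\tsc}{\textsc}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Id}{Id}

\title{Perfectly Sampling $k\ge\Delta+1$ Colorings of Bounded-Degree Graphs\\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\Delta$, we give a randomized algorithm whose input is an $n$-vertex graph of maximum degree $\Delta$ and any $k\ge\Delta+1$. It outputs an \emph{exactly} uniform proper $k$-coloring in expected time $n(\log n)^{O_\Delta(1)}\log k$. Earlier perfect samplers that run in nearly linear time on general graphs need $(5/2+o(1))\Delta$ colors, which is the limit of the standard bounding chain method. Our bound is within one color of optimal unless $\mathsf{NP}=\mathsf{RP}$, and it extends to lists of size $\deg(v)+1$.

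The algorithm uses no coupling. It runs a Markov chain that alternates between two sparse sets of vertices, and removes the remaining bias by a rejection step that rarely has to be evaluated. This step can be implemented because the trajectory of the chain, conditioned on arbitrary endpoints, has weak interactions in operator norm. We deduce this from the three-color inequality in Mizgerd's recent proof of Jerrum's conjecture.
\end{abstract}

\section{Introduction}
A \emph{$k$-coloring} of a graph $G=(V,E)$ assigns to each vertex a color from $[k]=\{1,\dots,k\}$, with different colors at the two ends of every edge. If $G$ has maximum degree $\Delta$ and $k\ge\Delta+1$, the greedy algorithm finds one in linear time. We show that for bounded $\Delta$, a \emph{perfectly uniform} one costs only a polylogarithmic factor more.

\subsection{Approximate and perfect samplers for $k$-colorings}
Jerrum \cite{Jer} proved that the Glauber dynamics mixes rapidly when $k>2\Delta$, and conjectured that $k\ge\Delta+2$ suffices. The ratio $k/\Delta$ needed for approximate sampling fell to $11/6$ \cite{Vig} and then, for large $\Delta$, to $1.809$ \cite{CV}, $1.7408$ \cite{LO}, $1+1/e+o(1)$ \cite{Yang} and $1+o(1)$ \cite{Bob}. Mizgerd \cite{Miz} has now proved the conjecture, and reports an independent proof by Shi and Shao. In the other direction, approximate sampling is $\mathsf{NP}$-hard for $3\le k<\Delta$ \cite{GSV,GGHSV}.

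Fast perfect samplers have lagged well behind. Huber \cite{Hub} combined coupling from the past \cite{PW} with bounding chains, and needed about $\Delta^2$ colors. Bhandari and Chakraborty \cite{BC} reached $k>3\Delta$. Jain, Sah and Sawhney \cite{JSS} reached $(8/3+o(1))\Delta$ and asked whether one can pass $5\Delta/2$. Ding, Liu, Yin and Zhou \cite{DLYZ} attained $(5/2+o(1))\Delta$, and showed that bounding chains with the standard contraction property can go no further. For bounded $\Delta$, these samplers all take nearly linear time. Linear time is possible with $3.637\Delta+O(1)$ colors \cite{BH}, or under strong spatial mixing on graphs of subexponential growth \cite{FGY}.

With fewer colors, perfect samplers have come from general reductions that are much slower. One goes through deterministic approximate counting \cite{JVV}, and gives a polynomial whose degree depends on $\Delta$. Another, developed by G\"obel, Liu, Manurangsi and Pappik \cite{GLMP}, runs a Markov chain until its error is exponentially small and then repairs the error by brute force. Together with \cite{Miz} it covers $k\ge\Delta+2$. It uses order $n^2$ steps, however, even when the mixing time is $O(n\log n)$.

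\subsection{Our result}
We obtain nearly linear time throughout the range of the greedy algorithm.

\begin{theorem}\label{thm:main}
For every $\Delta$ there are a constant $C=C(\Delta)$ and a randomized algorithm with the following property. Given a graph with $n\ge2$ vertices and maximum degree at most $\Delta$, and an integer $k\ge\Delta+1$, it outputs an exactly uniform $k$-coloring in expected time $O_\Delta(n(\log n)^{C}\log k)$.
\end{theorem}

The range $k>3\Delta$ is the theorem of \cite{BC}, where the time is $O_\Delta(n\log^2n\log k)$. The finitely many remaining values of $k$ are covered by the following list version.

\begin{theorem}\label{thm:list}
For every $k\ge3$ there is a constant $C=C(k)$ with the following property. Given a graph with $n\ge2$ vertices and lists $L(v)\subseteq[k]$ with $|L(v)|\ge\deg(v)+1$, the algorithm \tsc{PerfectSampler} outputs an exactly uniform proper list coloring in expected time $O_k(n(\log n)^C)$.
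\end{theorem}

\begin{remark}
The exponent $C$ grows very quickly with $\Delta$. For unbounded degree we prove only a polynomial bound (Corollary~\ref{cor:slow}), so the samplers of \cite{JSS,DLYZ} remain faster in their range. Theorem~\ref{thm:list} uses two outside results as black boxes: a Bernoulli factory of Nacu and Peres (Theorem~\ref{thm:NP}) and Mizgerd's three-color inequality (Theorem~\ref{thm:Miz}). The latter is what makes $\Delta+1$ colors enough. Our contribution is the passage from it to exact samples in nearly linear time.
\end{remark}

\subsection{Organization}
Section~\ref{sec:reject} describes the rejection step. It reduces perfect sampling to estimating the transition probabilities of a chain. Section~\ref{sec:overview} defines \tsc{PerfectSampler} and explains the ideas behind it. Section~\ref{sec:tools} proves the estimates on list colorings that we need, and Section~\ref{sec:analysis} uses them to analyze the sampler. Section~\ref{sec:open} lists open problems. Appendix~\ref{app} contains the construction of the two sparse sets.

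\section{Rejection sampling from a mixing chain}\label{sec:reject}

\subsection{The correction step}
Let $Q$ be a Markov kernel with positive entries on a finite set, and let $\pi$ be its stationary distribution. Put
\[\kappa(x,y)=1-\frac{\pi(y)}{Q(x,y)}.\]
Suppose we have a state $x_0$ and the following two routines.
\begin{enumerate}[(P1)]
\item For every $x$, $\tsc{Step}(x)$ samples from $Q(x,\cdot)$ in expected time at most $T_1$.
\item For all $x,y$, $\tsc{Estimate}(x,y)$ returns a rational number in $[-1/2,1/2]$ with mean exactly $\kappa(x,y)$, in expected time at most $T_2$.
\end{enumerate}
Fix an integer $m\ge1$ and let $\delta=2^{-m}$. The procedure \tsc{Correct} repeats the following trial independently until it produces an output.
\begin{enumerate}
\item For $i=1,\dots,m$, let $x_i=\tsc{Step}(x_{i-1})$.
\item With probability $(1-\delta)/(1+\delta)$, output $x_m$.
\item Otherwise compute $K=\prod_{i=1}^m\tsc{Estimate}(x_{i-1},x_i)$, using independent calls, and output $x_m$ with probability $(\delta-K)/(2\delta)$.
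\end{enumerate}

\begin{lemma}\label{lem:correct}
The output of \tsc{Correct} has law exactly $\pi$. If arithmetic has unit cost, its expected running time is $O(mT_1+2^{-m}mT_2)$.
\end{lemma}
\begin{proof}
Since $|K|\le\delta$, the third step is well defined. Let $\Pi$ be the matrix with every row equal to $\pi$. Then $Q(x,y)\kappa(x,y)=(Q-\Pi)(x,y)$. Also $(Q-\Pi)^m=Q^m-\Pi$, because $Q\Pi=\Pi Q=\Pi^2=\Pi$. Imagine that $K$ is generated in every trial. Then
\[\E[K\mathbf 1_{x_m=y}]=(Q-\Pi)^m(x_0,y)=Q^m(x_0,y)-\pi(y),\]
so $\E[(1-K)\mathbf 1_{x_m=y}]=\pi(y)$. Given the trajectory and $K$, the trial produces an output with probability
\[\frac{1-\delta}{1+\delta}+\frac{2\delta}{1+\delta}\cdot\frac{\delta-K}{2\delta}=\frac{1-K}{1+\delta}.\]
Thus a trial outputs $y$ with probability $\pi(y)/(1+\delta)$. The expected number of trials is $1+\delta$, and each reaches the third step with probability at most $2\delta$.
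\end{proof}

If $T_2$ is any polynomial in $n$, then $m=O(\log n)$ makes the second term negligible. So \tsc{Estimate} is allowed to be slow.

\subsection{Two tools for building \tsc{Estimate}}
The first is the brute-force correction mentioned in the introduction (see \cite{GLMP}).

\begin{lemma}\label{lem:brute}
Consider a reversible chain on at most $2^N$ states, with nonnegative eigenvalues and spectral gap at least $1/N$. Suppose that its stationary probabilities $\pi(x)$ are at least $2^{-N}$, and that $\pi$ and the transition matrix are rational and computable in time $2^{O(N)}$. If a starting state is given and each step can be simulated exactly in expected time $N^{O(1)}$, then $\pi$ can be sampled exactly in expected time $N^{O(1)}$.
\end{lemma}
\begin{proof}
The law $\nu$ of the chain after $t=N(N+N^2)$ steps satisfies $|\nu/\pi-1|\le 2^Ne^{-t/N}\le\zeta$ pointwise, where $\zeta=2^{-N^2}$. With probability $1/(1+\zeta)$, output a sample from $\nu$. Otherwise compute the distribution $((1+\zeta)\pi-\nu)/\zeta$ in time $2^{O(N)}$ and sample from it.
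\end{proof}

The second tool shrinks the range of an estimator without changing its mean. A \emph{$p$-coin} is a source of independent bits with unknown mean $p$.

\begin{theorem}[{\cite[Theorem~1]{NP}}]\label{thm:NP}
There is an algorithm that, for every $p\in[0,5/12]$, simulates a flip of a $2p$-coin from a $p$-coin. Its expected cost is bounded by an absolute constant.
\end{theorem}

\begin{lemma}\label{lem:shrink}
Let $M\ge1$ and $0<\eta\le1/4$ be rational. Suppose we can draw independent copies of a rational random variable $Y\in[0,M]$ whose mean $r$ satisfies $|r-1|\le\eta$. Then we can generate a random variable in $[1-8\eta,1+8\eta]$ with mean $r$, using $(M/\eta)^{O(1)}$ copies and other operations in expectation.
\end{lemma}
\begin{proof}
We can complement a coin, and we can multiply its mean by a known rational in $[0,1]$. For $p\in[3/8,5/8]$, two uses of Theorem~\ref{thm:NP} therefore implement
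\[p\mapsto\tfrac23p\mapsto\tfrac43p\mapsto1-\tfrac43p\mapsto\tfrac34-p\mapsto\tfrac32-2p\mapsto2p-\tfrac12 .\]
This doubles $p-\frac12$ at constant expected cost.

One copy of $Y$ gives a flip of a coin with mean $\frac12+\frac{r-1}{2M}$. Let $j$ be the largest integer with $2^j\eta/(2M)\le1/8$, and apply the doubling $j$ times to obtain a bit $b$. With $a=2M/2^j<16\eta$, the mean of $b$ is $\frac12+(r-1)/a$. Output $1+a(b-\frac12)$.
\end{proof}

\section{Overview of \tsc{PerfectSampler}}\label{sec:overview}

\subsection{Notation}
Fix $k\ge3$. Implicit constants may depend on $k$, except in Corollary~\ref{cor:slow}. An \emph{instance} is a pair $I=(G,L)$ with $L(v)\subseteq[k]$ and $|L(v)|\ge\deg(v)+1$ for every $v$. In particular, all degrees are below $k$. Let $\Omega_I$ be the set of its proper list colorings, which is nonempty by the greedy algorithm, and let $\mu_I$ be the uniform distribution on $\Omega_I$. We write $B(v,r)$ for the ball of radius $r$ about $v$.

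Let $z$ be a proper list coloring of $G[D]$. We form $I^z$ by deleting $D$ and removing from each remaining list the colors of the deleted neighbors. This is again an instance. Hence $z$ extends to all of $G$, and $\mu_{I^z}$ is the law of the remaining colors given $z$.

A set $D$ is \emph{$R$-separated} if its vertices are at pairwise distance at least $R$. When $R\ge2$, every element of $X_D=\prod_{v\in D}L(v)$ is proper, and we put
\[Z_D(z)=|\Omega_{I^z}|\qquad(z\in X_D).\]
The marginal of $\mu_I$ on $D$ is proportional to $Z_D$.

Let $f$ be a function on a finite product $\prod_iX_i$. We write $z^{ia}$ for $z$ with its $i$th coordinate set to $a\in X_i$, and $\nabla_{ia}f(z)=f(z^{ia})-f(z)$. The vector $\nabla f(z)$ is indexed by the pairs $(i,a)$. The symmetric matrix $\nabla^2f(z)$ has entries $\nabla_{ia}\nabla_{jb}f(z)$ for $i\ne j$, and $0$ for $i=j$. We use $|\cdot|$ for the Euclidean norm of a vector, and $\|\cdot\|$ for the operator norm of a matrix or the $L^2$ norm of a function.

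Finally, set
\[\beta=k^k,\qquad\eps=\beta^{-6},\]
and let $R=R(k)$ be the constant from Lemma~\ref{lem:hessian} below.

\subsection{Finding two separated sets}
Progress is measured by $b(G)=\max_v|B(v,3R)|$, which is at most $k^{3R+1}$.

\begin{proposition}\label{prop:sets}
Let $G$ be connected, with $n$ vertices and degrees below $k$. In time $O(n)$ one can either verify that $G$ lies in a ball of radius $R$, or find disjoint nonempty sets $A_0,A_1$ such that $A_0\cup A_1$ is $R$-separated and $b(G-A_0),\,b(G-A_1)<b(G)$.
\end{proposition}

The proof is a greedy construction, given in Appendix~\ref{app}.

\subsection{Our construction of \tsc{PerfectSampler}}\label{sec:construction}
Given $A_0$ and $A_1$, write $A_t=A_{t\bmod2}$. The \emph{alternating chain} moves from $z_t\in X_{A_t}$ to $z_{t+1}\in X_{A_{t+1}}$ by drawing a coloring from $\mu_{I^{z_t}}$ and restricting it to $A_{t+1}$. For $x\in X_{A_0}$, let $Q_t(x,\cdot)$ be the law of $z_t$ given $z_0=x$. All its entries are positive when $t\ge1$. For even $t$, the marginal of $\mu_I$ on $A_0$ is stationary for $Q_t$.

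\tsc{PerfectSampler} treats the components of its input independently. On a connected instance $I$ with $n$ vertices it has three phases.
\begin{itemize}
\item Phase 1 (Choosing the sets): Apply Proposition~\ref{prop:sets}. If $G$ lies in a ball of radius $R$, list its $O(1)$ colorings and output a uniform one.
\item Phase 2 (Coloring $A_0$): Let $T$ be the least even integer with $2^T\ge200\beta^2kn^3$. Run \tsc{Correct} for $Q=Q_T$ from an arbitrary $x_0\in X_{A_0}$, with $m=\lceil c\log_2n\rceil$. Here \tsc{Step} makes $T$ moves of the alternating chain, each by a recursive call to \tsc{PerfectSampler}. The routine \tsc{Estimate} and the constant $c$ come from Lemma~\ref{lem:estimate}. Let $y$ be the output.
\item Phase 3 (Coloring the rest): Output $y$ together with $\tsc{PerfectSampler}(I^y)$.
\end{itemize}

\subsection{Key ideas}
\subsubsection{Replacing coalescence by a weight}
Coupling from the past must certify that all starting states have merged, and the barrier at $5\Delta/2$ is a barrier to such certificates. \tsc{Correct} follows a single trajectory and gives it a weight that is always within $2^{-m}$ of $1$. Bernoulli factories have been used before to sample perfectly from uniformly ergodic chains, for instance by Lee, Doucet and {\L}atuszy\'nski \cite{LDL} for chains with an atom.

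\subsubsection{Choosing a chain whose bridges can be sampled}
The weight involves the exponentially small numbers $Q(x,y)$, which forward simulation cannot estimate. Ratios of these numbers are expectations over \emph{bridges}, that is, trajectories conditioned on both endpoints. We do not know how to sample bridges of the Glauber dynamics. A bridge of the alternating chain records only the colors of widely separated vertices, and we show that the Hessian of its log-density has small operator norm. Such a measure satisfies a Poincar\'e inequality. This gives both a sampler for bridges and a pointwise mixing bound for $Q_T$. We never need to bound a sum of absolute influences.

\subsubsection{Recursion of bounded depth}
A move of the alternating chain is itself a perfect sampling problem, with a smaller value of $b$. So the recursion has bounded depth, and each level costs a factor $O(\log^2n)$. Chen and Feng \cite{CF} used a recursion of bounded depth on large blocks for approximate sampling.

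\section{Poincar\'e inequalities and separated sets}\label{sec:tools}

\subsection{List colorings}
We first recall the tree dynamics of \cite{Miz}. Let $H$ be a graph in which some vertices are \emph{marked}, and take a uniform proper coloring of $H$ from a fixed palette. For a pair of colors $\alpha$, condition on the set of vertices colored from $\alpha$ and on all colors outside this set. Each component of the subgraph induced by this set has two colorings, and they are chosen independently and uniformly. A function $f$ thus has a conditional Fourier expansion $\sum_S\hat f_\alpha(S)\chi_S$ over sets $S$ of components.

Call a component \emph{free} if it is a tree with no marked vertex. If $S$ contains a free component, let $T_S$ be a smallest one, with ties broken by a fixed order on vertex sets. From now on, sums over $S$ include only such sets. Let $P_{\alpha,s}$ be the orthogonal projection that resamples all free components with at most $s$ vertices, and put
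\[\mc T_\alpha=\int_1^\infty(\Id-P_{\alpha,s})\frac{ds}{s^2},\qquad\mc T=\sum_\alpha\mc T_\alpha .\]
Then $\mc T_\alpha$ multiplies $\chi_S$ by $1/|T_S|$, and annihilates it if $S$ has no free component. Write $\partial T_S$ for the set of edges of $H$ with exactly one end in $T_S$.

\begin{theorem}[{\cite[Lemma~2.2]{Miz}}]\label{thm:Miz}
Suppose that the palette has three colors and $H$ is three-colorable. For every set of marked vertices and every real function $f$,
\[\|\mc Tf\|^2\ge\sum_\alpha\E\sum_S\frac{|T_S|+2-|\partial T_S|}{2|T_S|^2}\,\hat f_\alpha(S)^2.\]
\end{theorem}

Given an instance $I$, form $H$ from $G$ by attaching to each $v$ one marked leaf for each color in $[k]\setminus L(v)$. Identify $\Omega_I$ with the $k$-colorings of $H$ in which every new leaf has its designated color. Marked vertices never change color, so the operators above act on $L^2(\mu_I)$.

The next lemma is \cite[Theorem~2.1]{Miz}, extended to lists and to one spare color. The first half of the proof is Mizgerd's computation.

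\begin{lemma}\label{lem:gap}
For every instance and every $f$, we have $\Var_{\mu_I}f\le2\langle f,\mc Tf\rangle$.
\end{lemma}
\begin{proof}
Work first with all $k$-colorings of $H$. For a triple of colors $\Gamma$, let $\mc T_\Gamma=\sum_{\alpha\subset\Gamma}\mc T_\alpha$. Operators belonging to disjoint pairs commute and are positive semidefinite. Each pair lies in $k-2$ triples, and two distinct overlapping pairs lie in exactly one. Hence
\[\|\mc Tf\|^2\ge\sum_\Gamma\|\mc T_\Gamma f\|^2-(k-3)\sum_\alpha\|\mc T_\alpha f\|^2.\]
For each $\Gamma$, condition on the set of vertices colored from $\Gamma$ and on the colors elsewhere, and apply Theorem~\ref{thm:Miz} to the induced subgraph. An edge of $\partial T_S$ is counted for exactly one $\Gamma\supset\alpha$. Writing $t=|T_S|$, the total coefficient of $\hat f_\alpha(S)^2$ is therefore
\[\frac{(k-2)(t+2)-|\partial T_S|-2(k-3)}{2t^2}\ge\frac1{2t}.\]
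Here we used $|\partial T_S|\le(k-1)t-2(t-1)$, which holds because unmarked vertices have degree at most $k-1$ in $H$. So $\|\mc Tf\|^2\ge\frac12\langle f,\mc Tf\rangle$, and every nonzero eigenvalue of $\mc T$ on $L^2(\mu_I)$ is at least $1/2$.

It remains to show that flips of free components connect $\Omega_I$. Suppose two list colorings differ by recoloring one vertex, or by exchanging the colors on one edge. Then they differ by such a flip. So it suffices to show that these two moves can give a vertex $v$ any chosen color $c\in L(v)$. We can then fix $v$ and induct on the remaining instance.

Let $a\ne c$ be the color of $v$. Call $u$ \emph{frozen} if it cannot be recolored on its own. Since $|L(u)|>\deg(u)$, the neighbors of a frozen $u$ have distinct colors, all in $L(u)$. Let $U$ be the set of neighbors of $v$ with color $c$.
\begin{itemize}
\item If $U$ is empty, recolor $v$ with $c$.
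\item If some vertex of $U$ is not frozen, recolor it.
\item If $U=\{u\}$ and $u$ is frozen, exchange the colors of $u$ and $v$.
\item If $|U|\ge2$ and all of $U$ is frozen, then $v$ is not frozen. Recolor $v$, and then give color $a$ to a vertex of $U$.
\end{itemize}
Each case either finishes or decreases $|U|$.
\end{proof}

\begin{corollary}\label{cor:slow}
For every instance, $\mu_I$ can be sampled exactly in expected time $(nk)^{O(1)}$, with an absolute exponent.
\end{corollary}
\begin{proof}
Choose $\alpha$ uniformly, choose $s\in[n]$ with $\mathbb P(s\ge j)=1/j$, and apply $P_{\alpha,s}$. This chain has operator $\Id-\mc T/\binom k2$. It is an average of projections and has gap at least $1/k^2$. Start from a greedy coloring and apply Lemma~\ref{lem:brute}.
\end{proof}

We also need a local form of Lemma~\ref{lem:gap}. Let $s_0=2k^2$ and $B_v=B(v,s_0)$. Let $E_v$ be conditional expectation under $\mu_I$ given the colors outside $B_v$, and put $\mc E(f)=\sum_v\|f-E_vf\|^2$.

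\begin{lemma}\label{lem:local}
For every instance and every $f$, we have $\Var_{\mu_I}f\le2k^2\mc E(f)$.
\end{lemma}
\begin{proof}
The range $s>s_0$ contributes at most $\binom k2s_0^{-1}\Var f\le\frac14\Var f$ to $\langle f,\mc Tf\rangle$. By Lemma~\ref{lem:gap},
\[\Var f\le4\sum_\alpha\langle f,(\Id-P_{\alpha,s_0})f\rangle.\]
Now $P_{\alpha,s_0}$ is the product of the commuting projections $P_\alpha^v$, where $P_\alpha^v$ resamples the free component of size at most $s_0$ with least vertex $v$, if there is one. Such a component lies in $B_v$. Hence $\Id-P_{\alpha,s_0}\preceq\sum_v(\Id-P_\alpha^v)\preceq\sum_v(\Id-E_v)$.
\end{proof}

\subsection{Separated sets}
Distant functions are almost uncorrelated, however many of them there are. The inequality \eqref{eq:detect} in the proof is the detectability lemma \cite{AALV}, in the form due to Anshu, Arad and Vidick \cite{AAV}.

\begin{lemma}\label{lem:far}
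For every $\theta>0$ there is $R_0=R_0(k,\theta)$ such that the following holds in every instance. If each $g_i$ depends only on the colors in $S_i$, and the sets $S_i$ are at pairwise distance at least $R_0$, then
\[\Big|\sum_{i\ne j}\Cov(g_i,g_j)\Big|\le\theta\sum_i\Var g_i .\]
\end{lemma}
\begin{proof}
We may assume that each $g_i$ has mean zero. Let $\ell=2s_0+1$ and $J=k^{\ell+1}$, so that balls of radius $\ell$ have at most $J$ vertices. If $v$ and $w$ are at distance more than $\ell$, then $B_v$ and $B_w$ are disjoint and nonadjacent, so $E_v$ and $E_w$ commute. Greedily split $V$ into $J$ classes, with all distances inside a class greater than $\ell$. A \emph{sweep} applies every $E_v$ once, class by class.

Suppose a sweep takes $\psi$ to $\psi'$, and let $d_w$ be the norm of the change made by $E_w$. By Pythagoras, $\sum_wd_w^2=\|\psi\|^2-\|\psi'\|^2$. For fixed $v$, follow the quantity $\|(\Id-E_v)\varphi\|$, where $\varphi$ is the current function. It is zero just after $E_v$ is applied. A later $E_w$ cannot increase it if $E_w$ commutes with $E_v$, and otherwise increases it by at most $d_w$. Thus $\|\psi'-E_v\psi'\|\le\sum_{w\in B(v,\ell)}d_w$, and Cauchy--Schwarz gives
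\begin{equation}\label{eq:detect}
\mc E(\psi')\le J^2\big(\|\psi\|^2-\|\psi'\|^2\big).
\end{equation}
Let $M=\lceil2k^2J^2/\theta\rceil$ and apply $M$ sweeps to $g_i$. By \eqref{eq:detect}, one of the $M$ resulting functions, say $h_i$, satisfies $2k^2\mc E(h_i)\le\theta\Var g_i$. It has mean zero.

If $\varphi$ depends only on a set $S$, then $E_v\varphi=\varphi$ unless $B_v$ meets $S$. The projections in one class commute. By the Markov property, applying any number of them to $\varphi$ gives a function of the colors within distance $\ell$ of $S$. So every function that appears during the $M$ sweeps depends only on the set $S_i'$ of vertices within distance $MJ\ell$ of $S_i$.

Let $S_i''$ be the set of vertices within distance $\ell$ of $S_i'$. Then $g_i-h_i$ is a sum of terms $(\Id-E_v)\varphi$ with $B_v\subseteq S_i''$. It is therefore orthogonal to every function of the colors outside $S_i''$.

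Take $R_0=2(MJ+1)\ell+1$, so that the sets $S_i''$ are disjoint. For $i\ne j$ we get $\langle g_i,g_j\rangle=\langle h_i,g_j\rangle=\langle h_i,h_j\rangle$. Consequently,
\[\sum_{i\ne j}\Cov(g_i,g_j)=\Var\Big(\sum_ih_i\Big)-\sum_i\Var h_i .\]
No $B_v$ meets two of the sets $S_i'$, so $\mc E(\sum_ih_i)=\sum_i\mc E(h_i)$. By Lemma~\ref{lem:local}, both terms on the right lie between $0$ and $\theta\sum_i\Var g_i$.
\end{proof}

We will use the following observation twice. Let $C$ be a symmetric matrix with $\|C\|\le1/2$, and suppose that $|\phi(t)-\lambda t|\le t^2$ for $|t|\le1/2$. If $\phi[C]$ denotes $\phi$ applied entrywise, then
\begin{equation}\label{eq:entrywise}
\|\phi[C]\|\le|\lambda|\,\|C\|+\|C\|^2 .
\end{equation}
Indeed, each row of $C$ has Euclidean norm at most $\|C\|$. So the symmetric matrix $\phi[C]-\lambda C$ has absolute row sums at most $\|C\|^2$.

\begin{lemma}\label{lem:hessian}
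There is $R=R(k)\ge5$ such that the following holds for every instance, every $R$-separated set $D$ and every $z\in X_D$. Put $\rho_{ia}(z)=Z_D(z^{ia})/Z_D(z)$.
\begin{enumerate}[(S1)]
\item $\rho_{ia}(z)$ is the mean under $\mu_{I^z}$ of a function with rational values in $[1/\beta,\beta]$ that can be evaluated in constant time.
\item Let $C(z)$ be the matrix with entries $\rho_{jb}(z^{ia})/\rho_{jb}(z)-1$ for $i\ne j$, and $0$ for $i=j$. Then $\|C(z)\|\le\eps$.
\item $\|\nabla^2\log Z_D(z)\|\le2\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R=R_0(k,\eps/(k\beta^4))+4$. For $i\in D$, let $S_i$ be the set of vertices at distance exactly two from $i$. Given $\sigma\in\Omega_{I^z}$ and $a\in L(i)$, let $N_{ia}(\sigma)$ count the proper list colorings of the neighborhood of $i$ that are compatible with color $a$ at $i$ and with $\sigma$ on $S_i$. Proper partial colorings extend, so $1\le N_{ia}\le\beta$. Put $g_{ia}=N_{ia}/N_{iz_i}$.

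Group colorings by their restriction to the complement of $B(i,1)$, or of $B(i,1)\cup B(j,1)$ when $j\ne i$. With expectations under $\mu_{I^z}$, this gives
\[\frac{Z_D(z^{ia})}{Z_D(z)}=\E g_{ia},\qquad\frac{Z_D((z^{ia})^{jb})}{Z_D(z)}=\E[g_{ia}g_{jb}].\]
The first identity is (S1). By the second, the entries of $C(z)$ with $i\ne j$ are $\Cov(\bar g_{ia},\bar g_{jb})$, where $\bar g_{ia}=g_{ia}/\E g_{ia}\in(0,\beta^2]$. In particular $C(z)$ is symmetric.

For a vector $\xi$, let $g_i=\sum_a\xi_{ia}\bar g_{ia}$. This function depends only on $S_i$, and $\sum_i\Var g_i\le k\beta^4|\xi|^2$. The sets $S_i$ are at pairwise distance at least $R-4$ in $G$, and hence in $G-D$. Lemma~\ref{lem:far}, applied to $I^z$, gives $|\xi^{\mathsf T}C(z)\xi|\le\eps|\xi|^2$. This is (S2). Finally, (S3) follows from \eqref{eq:entrywise} with $\phi(t)=\log(1+t)$.
\end{proof}

\subsection{Weakly interacting measures}
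For binary coordinates, a result of the following kind is due to Anari, Jain, Koehler, Pham and Vuong \cite{AJKPV}. We need larger alphabets, and use the discrete Bochner method of \cite{BCDP}.

\begin{lemma}\label{lem:weak}
Let $\pi\propto e^W$ be a distribution on a finite product space, and let $\Lambda\ge1$. Suppose that $|\nabla_{ia}W|\le\log\Lambda$ for all $(i,a)$ and that $\|\nabla^2W\|\le1/(4\Lambda)$, at every point. Then $\Var_\pi f\le\Lambda\,\E_\pi|\nabla f|^2$ for every $f$.
\end{lemma}
\begin{proof}
Let $c_{ia}=\exp(\nabla_{ia}W/2)\le\Lambda$. Define $\mc L_if=-\sum_ac_{ia}\nabla_{ia}f$ and $\mc L=\sum_i\mc L_i$. These operators are self-adjoint on $L^2(\pi)$, and
\[\langle f,\mc Lf\rangle=\tfrac12\,\E\sum_{i,a}c_{ia}(\nabla_{ia}f)^2.\]
Fix all coordinates except $i$, and let $p$ be the conditional law of that coordinate. The quadratic form of $\mc L_i$ is then $\frac12\sum_{a,b}\sqrt{p_ap_b}\,(f(a)-f(b))^2\ge\Var_pf$. So the nonzero eigenvalues of $\mc L_i$ are at least $1$, and $\|\mc L_if\|^2\ge\langle f,\mc L_if\rangle$.

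For $i\ne j$, consider a square with corners $z,z^{ia},z^{jb},(z^{ia})^{jb}$. The number
\[\pi(z)\,c_{ia}(z)\,c_{jb}(z)\exp\big(\nabla_{ia}\nabla_{jb}W(z)/4\big)\]
is the geometric mean of $\pi$ over the four corners. It is therefore the same whichever corner plays the role of $z$. At each corner, multiply the increments of $f$ towards the two adjacent corners. The four products add up to $(\nabla_{ia}\nabla_{jb}f(z))^2\ge0$. Summing over squares and writing $\xi_{ia}=c_{ia}\nabla_{ia}f$, we obtain
\[\E\sum_{a,b}\exp\big(\nabla_{ia}\nabla_{jb}W/4\big)\,\xi_{ia}\xi_{jb}\ge0 .\]
Subtract this from $\langle\mc L_if,\mc L_jf\rangle=\E\sum_{a,b}\xi_{ia}\xi_{jb}$ and sum over $i\neq j$. With $\phi(t)=1-e^{t/4}$, \eqref{eq:entrywise} gives
\[\sum_{i\ne j}\langle\mc L_if,\mc L_jf\rangle\ge\E\,\xi^{\mathsf T}\phi[\nabla^2W]\,\xi\ge-\frac{\E|\xi|^2}{4\Lambda}\ge-\frac12\langle f,\mc Lf\rangle .\]
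Hence $\|\mc Lf\|^2\ge\frac12\langle f,\mc Lf\rangle$. The kernel of $\mc L$ consists of the constants, so $\Var_\pi f\le2\langle f,\mc Lf\rangle\le\Lambda\,\E|\nabla f|^2$.
\end{proof}

\section{Analysis of \tsc{PerfectSampler}}\label{sec:analysis}
Fix a connected instance on $n$ vertices. Let $A_0,A_1$ and $T$ be as in Section~\ref{sec:construction}, and put $D=A_0\cup A_1$. The alternating chain moves from $z_s$ to $z_{s+1}$ with probability $Z_D(z_s,z_{s+1})/Z_{A_s}(z_s)$. Lemma~\ref{lem:hessian} applies to each of $D$, $A_0$ and $A_1$.

\subsection{Bridges can be sampled}
For $t\ge2$, $x\in X_{A_0}$ and $y\in X_{A_t}$, the \emph{bridge} $\pi^t_{x,y}$ is the law of $(z_1,\dots,z_{t-1})$ given $z_0=x$ and $z_t=y$. Thus
\begin{equation}\label{eq:bridge}
\pi^t_{x,y}(z_1,\dots,z_{t-1})\propto\prod_{s=0}^{t-1}Z_D(z_s,z_{s+1})\Big/\prod_{s=1}^{t-1}Z_{A_s}(z_s).
\end{equation}
It lives on a product space with one coordinate for each pair $(s,v)$ with $0<s<t$ and $v\in A_s$.

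\begin{lemma}\label{lem:bridge}
For all $2\le t\le T$ and all endpoints $x,y$, the following hold.
\begin{enumerate}[(B1)]
\item Under $\pi^t_{x,y}$, every function $f$ satisfies $\Var f\le\beta^3\,\E|\nabla f|^2$.
\item $\pi^t_{x,y}$ can be sampled exactly in expected time $n^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W$ be the logarithm of the right side of \eqref{eq:bridge}. Each coordinate occurs in three factors, so (S1) gives $|\nabla_{ia}W|\le\log\beta^3$. Divide the factors into three groups: numerators with even $s$, numerators with odd $s$, and denominators. Factors in the same group have disjoint sets of coordinates. So $\nabla^2W$ is a sum of three block diagonal matrices, each of norm at most $2\eps$ by (S3). Since $6\eps\le1/(4\beta^3)$, Lemma~\ref{lem:weak} gives (B1).

For (B2), write $\pi=\pi^t_{x,y}$ and consider the following chain on its states $\omega$. With probability $1/2$, do nothing. Otherwise choose a coordinate $i$ and a color $a\in[k]$ uniformly. If $a$ is in the list of that coordinate, move to $\omega^{ia}$ with probability $\rho/(1+\rho)$, where $\rho=\pi(\omega^{ia})/\pi(\omega)$. This chain is reversible and has nonnegative eigenvalues. Since $\rho\ge\beta^{-3}$, (B1) shows that its gap is $\Omega(1/(nT))$.

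We can simulate a step exactly without knowing $\rho$. By \eqref{eq:bridge}, $\rho$ is a product of three ratios of the form in (S1); for the denominator, the old and new states exchange roles. Corollary~\ref{cor:slow} and (S1) give independent unbiased estimates of these ratios with values in $[0,\beta]$. So we can flip a $(\rho/\beta^3)$-coin in expected polynomial time.

Now use the two-coin method \cite{GLR}. In each round, choose uniformly between this coin and a $(1/\beta^3)$-coin, and flip the chosen one. Stop at the first head, and move if it came from the first coin. The move has probability $\rho/(1+\rho)$, and the expected number of rounds is at most $2\beta^3$.

Every state has probability at least $(k\beta^3)^{-nT}$. The transition matrix and $\pi$ are rational, and enumeration computes them in time $2^{O(nT)}$. Lemma~\ref{lem:brute} with $N=O(nT)$ completes the proof.
\end{proof}

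\subsection{The alternating chain forgets its start}

\begin{lemma}\label{lem:forget}
If $x,x'\in X_{A_0}$ differ at one vertex, then for every $y\in X_{A_0}$,
\[\Big|\frac{Q_T(x',y)}{Q_T(x,y)}-1\Big|\le\frac1{100n}.\]
\end{lemma}
\begin{proof}
For $y\in X_{A_t}$ let $r_t(y)=Q_t(x',y)/Q_t(x,y)$, and let $\gamma_t=\max_y|\nabla r_t(y)|$. By (S1),
\begin{equation}\label{eq:r1}
r_1(y)=\frac{Z_D(x',y)}{Z_D(x,y)}\cdot\frac{Z_{A_0}(x)}{Z_{A_0}(x')}\in(0,\beta^2],
\end{equation}
so $\gamma_1\le\beta^2\sqrt{kn}$. We claim that $\gamma_{t+1}\le\gamma_t/2$ for $1\le t<T$.

Fix $y\in X_{A_{t+1}}$ and take expectations under $\pi^{t+1}_{x,y}$. Summing over the state at time $t$ gives $r_{t+1}(y)=\E\,r_t(z_t)$. By \eqref{eq:bridge}, replacing $y$ with $y^{jb}$ reweights the bridge by the density
\[w_{jb}(z_t)=\frac{\rho_{jb}(z_t,y)}{\E\,\rho_{jb}(z_t,y)}\in(0,\beta^2],\]
where $\rho_{jb}$ is defined using $D$. Hence $\nabla_{jb}r_{t+1}(y)=\Cov(r_t,w_{jb})$.

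Let $\xi$ be a unit vector and put $F=\sum_{j,b}\xi_{jb}w_{jb}$. For $i\in A_t$,
\[\nabla_{ia}F(z_t)=\sum_{j,b}C(z_t,y)_{ia,jb}\;\xi_{jb}\,w_{jb}(z_t).\]
So (S2) gives $|\nabla F|\le\eps\beta^2$ everywhere. By Cauchy--Schwarz and (B1),
\[\xi\cdot\nabla r_{t+1}(y)=\Cov(r_t,F)\le\beta^3\cdot\gamma_t\cdot\eps\beta^2\le\gamma_t/2,\]
which proves the claim.

Any two points of $X_{A_0}$ are joined by at most $n$ changes of one coordinate. Therefore
\[\max r_T-\min r_T\le n\gamma_T\le2^{1-T}\beta^2\sqrt k\,n^{3/2}\le\frac1{100n}.\]
The lemma follows because $r_T$ has mean $1$ under $Q_T(x,\cdot)$.
\end{proof}

\subsection{Implementing \tsc{Estimate}}

\begin{lemma}\label{lem:estimate}
There is a constant $c=c(k)\geq1$ such that (P2) holds for $Q=Q_T$ with $T_2=O(n^c)$. The routine makes no call to \tsc{PerfectSampler}.
\end{lemma}
\begin{proof}
First let $x,x'$ differ at one vertex. Only the first move of a trajectory depends on its starting state, so
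\[\frac{Q(x',y)}{Q(x,y)}=\E_{\pi^T_{x,y}}\,r_1(z_1),\]
with $r_1$ as in \eqref{eq:r1}. Sample the bridge using (B2). Then estimate the two factors of $r_1(z_1)$ independently, using (S1) and Corollary~\ref{cor:slow}. Their product lies in $[0,\beta^2]$ and has mean $Q(x',y)/Q(x,y)$. By Lemma~\ref{lem:forget}, we may apply Lemma~\ref{lem:shrink} with $\eta=1/(100n)$. This gives an estimate with the same mean and with values in $[1-8\eta,1+8\eta]$, in expected polynomial time.

Let $\pi$ be the marginal of $\mu_I$ on $A_0$. To run $\tsc{Estimate}(x,y)$, draw $x^*\sim\pi$ using Corollary~\ref{cor:slow}. Join $x$ to $x^*$ by at most $n$ changes of one coordinate. Estimate the ratio for each change independently as above, and let $Y$ be the product of the estimates. Then $\E[Y\mid x^*]=Q(x^*,y)/Q(x,y)$. Since $\pi$ is stationary, $\E Y=\pi(y)/Q(x,y)$. Moreover,
\[\tfrac12\le(1-8\eta)^n\le Y\le(1+8\eta)^n\le\tfrac32 .\]
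Return $1-Y$. All the time bounds used are uniform in $x$ and $y$.
\end{proof}

The values returned have $O(n\log n)$ bits. We take $c$ large enough that $O(n^c)$ also covers the arithmetic in the third step of \tsc{Correct} when $m=O(\log n)$.

\subsection{Completing the proof}
\begin{proof}[Proof of Theorem~\ref{thm:list}]
Let $n$ be the size of the original input. We show by induction on $b$ that, on every instance with $n'\le n$ vertices and $b(G)\le b$, the sampler is exact and has expected time at most $n'(C_0\log^2n)^b$. Here $C_0$ depends only on $k$. The case $b=1$ is an edgeless graph. Components are independent under $\mu_I$ and the time bound is additive, so we may assume that $G$ is connected. If $G$ lies in a ball of radius $R$, both claims are clear.

Otherwise, by Proposition~\ref{prop:sets}, each recursive call receives an instance with fewer vertices and a smaller value of $b$. By induction, \tsc{Step} samples exactly from $Q_T(x,\cdot)$, with $T_1=O(Tn'(C_0\log^2n)^{b-1})$. By Lemmas~\ref{lem:correct} and~\ref{lem:estimate}, the output $y$ of Phase 2 has exactly the marginal law of $\mu_I$ on $A_0$. Phase 3 draws the other colors from their conditional law given $y$. So the final coloring has law $\mu_I$.

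Our choice of $m$ gives $2^{-m}T_2=O(1)$. Since $m,T=O(\log n)$, the three phases take expected time
\[O\big(n'\log^2n\cdot(C_0\log^2n)^{b-1}\big),\]
where the implicit constant does not depend on $C_0$. This closes the induction when $C_0$ is large. Since $b(G)\le k^{3R+1}$, the theorem holds with $C=2k^{3R+1}$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:open}
On graphs of bounded degree, perfect sampling in nearly linear time needs no more colors than greedy coloring does. We have not obtained such a bound uniformly in the degree. Is there a perfect sampler for $k\ge\Delta+1$ with expected time $n(k\log n)^{O(1)}$? We do not know this even for approximate sampling. For fixed $\Delta$, Lemma~\ref{lem:correct} suggests a route to an absolute exponent: find a way to sample bridges of a local dynamics, so that no recursion is needed.

Unlike coupling from the past, our sampler needs its mixing bound in advance, through the choice of $R$ and $T$. It would be useful to have an algorithm near $\Delta+1$ that decides for itself when to stop. Finally, our argument uses randomness throughout. It does not give a deterministic polynomial-time approximation scheme for the number of $(\Delta+1)$-colorings.

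\appendix
\section{Proof of Proposition~\ref{prop:sets}}\label{app}
\begin{proof}
Choose a maximal $R$-separated set $D$ greedily. Every vertex is within distance $R-1$ of $D$. If $|D|=1$, then $G$ lies in a ball of radius $R$.

Otherwise, form an auxiliary graph on $D$ by joining points at distance at most $2R$ in $G$. This graph has no isolated vertex. To see this, assign each vertex of $G$ to a nearest point of $D$. Since $G$ is connected, some edge leaves the set of vertices assigned to a given point $p$. Its other end is assigned to a different point, which is within distance $2R-1$ of $p$.

Let $A_0$ be a maximal independent set of the auxiliary graph, and let $A_1=D\setminus A_0$. Each point of either set has an auxiliary neighbor in the other. So every ball of radius $3R$ in $G$ meets both $A_0$ and $A_1$. A ball of radius $3R$ in $G-A_s$ is contained in the corresponding ball of $G$ with $A_s$ removed. Hence $b(G-A_s)<b(G)$ for $s=0,1$. Each step examines balls of bounded size, so the total time is $O(n)$.
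\end{proof}

\end{document}
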